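\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\di}{\partial}
\newcommand{\dib}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\no}[1]{\|{#1}\|}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Supnorm and sharp $f$-H\"older estimates]{Supnorm and sharp $f$-H\"older estimates for $\dib$ on all bounded convex domains in $\C^2$, and a counterexample in $\C^3$}
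\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that supnorm estimates for the $\dib$-equation hold on every bounded convex domain in $\C^2$, with no assumption on the type or the smoothness of the boundary, and we determine the best modulus of continuity of the solutions on each such domain. For every $n\ge3$ we construct a smooth, bounded, convex domain in $\C^n$ on which supnorm estimates fail.
\\[2mm]{\it Mathematics Subject Classification}: 32W05, 32A26, 32F18.
\\[1mm]{\it Key words and phrases}: convex domain; infinite type; supnorm estimate; $f$-H\"older estimate; Henkin kernel; Riesz product.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Om$ be a bounded convex domain in $\C^n$. We say that \emph{supnorm estimates} hold on $\Om$ if, for every bounded $\dib$-closed $(0,1)$ form $\phi$, the equation
$$\dib u=\phi$$
has a solution with $\no u_\infty\lesssim\no\phi_\infty$. Here $A\lesssim B$ means that $A\le CB$ for a constant $C$, and $A\approx B$ means that $A\lesssim B\lesssim A$. This paper has two goals: to decide in which dimensions convexity alone implies supnorm estimates, and to find the exact gain in regularity when $n=2$.

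Supnorm and H\"older estimates are classical on smooth, bounded domains which are
\begin{itemize}
\item strongly pseudoconvex in $\C^n$ (see \cite{GL70}, \cite{He70}, \cite{Ke71}),
\item convex of finite type in $\C^n$ (see \cite{DFF99}, \cite{Cu01}),
\item or pseudoconvex of finite type in $\C^2$ (see \cite{FK88}, \cite{Ra90}).
\end{itemize}
They can fail on smooth pseudoconvex domains, as shown by Sibony \cite{Si80} in $\C^3$, by Berndtsson \cite{Be93} in $\C^2$, and recently by Du \cite{Du26} for domains of finite type in $\C^n$, $n\ge3$. On smooth convex domains in $\C^2$, Polking \cite{Po91} obtained $L^p$ estimates for $1<p<\infty$, and Range \cite{Ra92} obtained estimates in H\"older norms and in BMO. Whether supnorm estimates hold on these domains is Problem 6.4.1 of \cite{BFGK}. Forn\ae ss and Kim \cite[Problem 3]{FK15} ask the same question for $C^1$ boundaries.

In infinite type, positive answers were known for special classes (see \cite{Ve84}, \cite{FLZ11}, \cite{Kh13}, \cite{HKR14}, \cite{Ha19}). Our starting point is the following class from \cite{Kh13}, which extends that of Forn\ae ss, Lee and Zhang \cite{FLZ11}. The domain $\Om\subset\C^2$ is smooth, bounded and convex. Its boundary is strongly convex outside a compact subset of a neighborhood $U$ of $0\in b\Om$, and
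\begin{equation}\label{Om1}
\Om\cap U=\{\rho(z)=F(|z_1|^2)+\varrho(z)<0\}
\end{equation}
or
\begin{equation}\label{Om2}
\Om\cap U=\{\rho(z)=F(|\Re z_1|^2)+\varrho(z)<0\}.
\end{equation}
Here $\varrho$ is convex with $\di\varrho/\di z_2\ne0$, and $F$ is convex and strictly increasing, with $F(0)=0$ and inverse $F^*$. For a positive nondecreasing function $f$, the \emph{$f$-H\"older space} $\Lambda^f(\Om)$ consists of the continuous functions $u$ on $\Om$ for which
$$\no u_f=\no u_\infty+\sup_{z\ne z'}f(|z-z'|^{-1})\,|u(z)-u(z')|<\infty .$$

\begin{theorem}[Khanh \cite{Kh13}]\label{tK}
Put $j=0$ in the case \eqref{Om1} and $j=1$ in the case \eqref{Om2}. If $|\ln t|^j\ln F(t^2)$ is integrable near $t=0$, then every bounded $\dib$-closed $(0,1)$ form $\phi$ has a solution with $\no u_f\lesssim\no\phi_\infty$, where
$$f(d^{-1})=\Big(\int_0^d\sqrt{F^*(t)}\,\big|\ln\sqrt{F^*(t)}\big|^j\,\frac{dt}t\Big)^{-1}.$$
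\end{theorem}

We remove every hypothesis except boundedness and convexity, and we obtain the optimal $f$. Let $\delta_{b\Om}$ denote the distance to $b\Om$. By a \emph{disc} of center $p$ and radius $R$ we mean a set $\{p+\lambda V:\lambda\in\C,\ |\lambda|<R\}$ with $|V|=1$. Define
$$\tau(d)=\tau_\Om(d)=\sup\{R:\ \Om\text{ contains a disc of radius $R$ whose center $p$ has }\delta_{b\Om}(p)\le d\}.$$
Our main result is the following.

\begin{theorem}\label{t1}
Let $\Om$ be any bounded convex domain in $\C^2$.

(i) There is a linear operator $T$ such that, for every bounded $\dib$-closed $(0,1)$ form $\phi$ on $\Om$, we have $\dib T\phi=\phi$ and
$$\no{T\phi}_\infty\le C\diam(\Om)\no\phi_\infty,\qquad
|T\phi(z)-T\phi(z')|\le C\,\tau(|z-z'|)\no\phi_\infty$$
for $z,z'\in\Om$. The constant $C$ depends only on the ratio of the diameter of $\Om$ to its inradius.

(ii) Conversely, if every such $\phi$ has a solution in $\Lambda^f(\Om)$, then $f(d^{-1})\lesssim\tau(d)^{-1}$ for small $d$.
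\end{theorem}

\begin{corollary}\label{c1}
Let $\Om$ be as in \eqref{Om1} or \eqref{Om2}, with no integrability condition on $F$. Then $\no{T\phi}_f\lesssim\no\phi_\infty$, where $f(d^{-1})=1/\sqrt{F^*(d)}$ for small $d$. If $\varrho$ depends only on $z_2$, this $f$ is best possible.
\end{corollary}

The restriction to two variables is necessary.

\begin{theorem}\label{t2}
For every $n\ge3$ there are a bounded convex domain $\Om\subset\C^n$ with $C^\infty$ boundary and a $\dib$-closed $(0,1)$ form $\phi$, continuous on $\bar\Om$, such that $\dib u=\phi$ has no bounded solution on $\Om$.
\end{theorem}

\begin{example}
In both cases \eqref{Om1} and \eqref{Om2}, Corollary \ref{c1} gives the following.
\begin{enumerate}
\item If $F(t^2)=\exp(-1/t^\alpha)$ near $0$, then $f(d^{-1})=|\ln d|^{1/\alpha}$ for every $\alpha>0$. Theorem \ref{tK} requires $\alpha<1$ and gives at best $|\ln d|^{1/\alpha-1}$.
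\item If $F(t^2)=\exp\big(-1/(t|\ln t|^\alpha)\big)$ near $0$, then $f(d^{-1})\approx|\ln d|\,(\ln|\ln d|)^\alpha$ for every $\alpha>0$. The range $0<\alpha\le1$ is left open at the end of \cite{Kh13}.
\end{enumerate}
\end{example}

\begin{remark}
By compactness, $\tau(d)\to0$ as $d\to0$ exactly when $b\Om$ contains no disc. In that case $T\phi$ extends continuously to $\bar\Om$ for every bounded $\phi$.
\end{remark}

The operator $T$ is not Henkin's. We split the singular part of the Henkin kernel according to the radius $r$ of the discs that fit near the boundary, and we localize each piece by a holomorphic weight. This changes the solution by a holomorphic function. We then estimate each piece by $r$, using Stokes' theorem and the equation $\dib\phi=0$ instead of the absolute value of the kernel. Holomorphic weights are familiar from Berndtsson and Andersson \cite{BA82}, and measuring a convex boundary by inscribed discs goes back to McNeal \cite{Mc92}. The domain in Theorem \ref{t2} is a truncated tube over the light cone. That proof combines a Riesz product with an iteration in the spirit of the construction of inner functions \cite{Al82}.

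\section{Preliminaries}\label{s2}

In Sections \ref{s2}--\ref{s5} we have $\Om\subset\C^2$. After a translation and a dilation, we assume that
$$B(0,a_0)\subset\Om\subset B(0,1).$$
In Sections \ref{s2}--\ref{s4} all constants depend only on $a_0$. We begin with a property of $\tau$, analogous to a theorem of Figiel \cite{Fi76} on the modulus of convexity.

\begin{lemma}\label{ltau}
If $0<d\le2$ and $D\ge d$, then $\tau(d)\gtrsim d^{1/2}$ and $\tau(D)\lesssim(D/d)^{1/2}\tau(d)$.
\end{lemma}

\begin{proof}
If $|\nu|=1$ and $0<\eps<1$, the unit ball contains the disc of center $(1-\eps)\nu$, radius $\sqrt\eps$ and direction $(\bar\nu_2,-\bar\nu_1)$. Applying this to the largest ball $B(0,R)\subset\Om$, at a point of contact with $b\Om$, gives the first inequality.

Now let $\Om$ contain a disc of radius $R\le1$ whose center is within $D$ of $b\Om$. If $R\le2D$, then $R\le(2D)^{1/2}\lesssim(D/d)^{1/2}\tau(d)$. Suppose that $R>2D$, and choose coordinates by a rigid motion so that the disc is $\{|z_1|<R,\ z_2=0\}$. Let $s$ be maximal such that $\Om$ contains the ellipsoid $\{4|z_1|^2/R^2+|z_2|^2/s^2<1\}$. Then $0<s\le D$. In the coordinates $(2z_1/R,z_2/s)$ the ellipsoid is the unit ball, and it touches $b\Om$ at a point $\nu$. Since $\Om$ lies in $\{\Re\langle\cdot,\nu\rangle<1\}$, we have $|\nu_1|\le\frac12$, and so $|\nu_2|\ge\frac12$. In the original metric, the disc described above therefore has radius at least $R\sqrt\eps/4$, and its center is within $2\eps s$ of the supporting hyperplane. Take $\eps=d/(2D)$.
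\end{proof}

It suffices to prove Theorem \ref{t1}.(i) when $\Om$ is smooth and strictly convex and $\phi$ is smooth on $\bar\Om$, with constants depending only on $a_0$. Indeed, exhaust a general $\Om$ by such domains $\Om_k\Subset\Om$, and let $\phi_k$ be mollifications of $\phi$ on $\bar\Om_k$. For fixed $d$ and large $k$ we have $\tau_{\Om_k}(d)\le\tau_\Om(2d)\lesssim\tau_\Om(d)$. The solutions $T_k\phi_k$ are uniformly bounded. They are locally equicontinuous by the Bochner--Martinelli formula, because the $\phi_k$ are uniformly bounded. Their limit along a fixed free ultrafilter is linear in $\phi$ and has the required properties. Until the end of Section \ref{s4} we make these smoothness assumptions, and we normalize $\no\phi_\infty\le1$.

We recall Henkin's solution (see \cite{He70}, \cite{Ra86}). Let $\rho$ be a defining function, and put $\rho_j=\di\rho/\di\zeta_j$ and $\om(\zeta)=d\zeta_1\wedge d\zeta_2$. Then $\dib(\mathcal H\phi+\mathcal B\phi)=\phi$. Here $\mathcal B\phi$ is the Bochner--Martinelli integral of $\phi$ over $\Om$ and, with an absolute constant $c_0$,
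\begin{equation}\label{H}
\mathcal H\phi(z)=c_0\int_{b\Om}\frac{\rho_1(\zeta)(\bar\zeta_2-\bar z_2)-\rho_2(\zeta)(\bar\zeta_1-\bar z_1)}
{\big(\rho_1(\zeta)(\zeta_1-z_1)+\rho_2(\zeta)(\zeta_2-z_2)\big)|\zeta-z|^2}\,\phi\wedge\om(\zeta).
\end{equation}
The function $\mathcal B\phi$ has bounded $C^{1/2}$ norm, which is enough by Lemma \ref{ltau}. The integrand in \eqref{H} does not depend on the choice of $\rho$ and is invariant under unitary maps. Using a partition of unity with a bounded number of terms, we may multiply it by a function $\chi\in C_c^\infty(B(p^0,a_0/8))$ with $|\chi|+|\nabla\chi|\lesssim1$, where $p^0\in b\Om$. We may also assume that $p^0=(0,-|p^0|)$.

Write $t=\Im\zeta_2$. Over the ball $|(\zeta_1,t)|<a_0$, the lower part of $b\Om$ is the graph $\Re\zeta_2=h(\zeta_1,t)$ of a smooth convex function with $-1\le h<0$. Outside the closed ball of radius $a_0/2$, redefine $h$ as the supremum of its tangent affine functions at the points of that ball. Then $h$ is convex on $\C\times\R$, with Lipschitz constant at most $2/a_0$. Set
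$$\rho(z)=h(z_1,\Im z_2)-\Re z_2,\qquad \Sigma=\{\rho=0,\ |(\zeta_1,t)|\le a_0/4\}.$$
We have $\Om\subset\{\rho<0\}$, and the two sets coincide in the $a_0/4$-neighborhood of $\Sigma$. On $\Sigma$ we use the measure $d\sigma=dA(\zeta_1)\,dt$, where $dA$ is area measure. For $\zeta\in\Sigma$ define
$$\alpha(\zeta)=\frac{\di h}{\di t},\qquad m(\zeta)=\frac2{1+i\alpha}\frac{\di h}{\di\zeta_1},\qquad
\Phi(z,\zeta)=z_2-\zeta_2-m(\zeta)(z_1-\zeta_1).$$
The functions $\alpha$ and $m=-\rho_1/\rho_2$ are bounded. Since $h$ lies above its tangent planes,
\begin{equation}\label{supp}
\Re\big[(1+i\alpha(\zeta))\Phi(z,\zeta)\big]\ge-\rho(z)\qquad(z\in\C^2,\ \zeta\in\Sigma).
\end{equation}
Thus, for $z\in\Om$, the number $\Phi$ lies in a fixed sector which avoids the negative real axis, and
\begin{equation}\label{sector}
|\Phi(z,\zeta)+s|\approx|\Phi(z,\zeta)|+s\qquad(s\ge0).
\end{equation}

From now on $v=z_1-\zeta_1$. A direct computation shows that the fraction in \eqref{H} equals
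$$-\frac1{v\,\Phi(z,\zeta)}+\frac1v\cdot\frac{\bar z_2-\bar\zeta_2}{|z-\zeta|^2}.$$
The second term contributes a function with bounded $C^{1/2}$ norm. To see this, replace $z$ by $z'$, and put $v'=z_1'-\zeta_1$ and $d=|z-z'|$. The two factors change by at most constant multiples of $d^{1/2}(|v|^{-3/2}+|v'|^{-3/2})$ and $d^{1/2}(|z-\zeta|^{-3/2}+|z'-\zeta|^{-3/2})$. The resulting products have bounded integrals, as one sees by integrating first in $t$. It therefore remains to show that
\begin{equation}\label{M}
\mathcal M\phi(z)=\int_\Sigma\frac{\chi(\zeta)}{v\,\Phi(z,\zeta)}\,\phi\wedge\om(\zeta)
\end{equation}
satisfies the estimates of Theorem \ref{t1}.(i) after we add a holomorphic function depending linearly on $\phi$.

\section{Estimates on the support function}\label{s3}

For $\zeta\in\C^2$ and $r>0$ define
$$e_r(\zeta)=\min_{\mu\in\C}\,\max_{|s|\le r}\big[\rho(\zeta+(s,\mu s))-\rho(\zeta)\big],\qquad
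\eta_r(\zeta)=\frac1r\int_r^{2r}e_R(\zeta)\,dR .$$
The minimum exists because the maximum tends to infinity with $|\mu|$. Both functions are independent of $\Re\zeta_2$, and they are Lipschitz in $\zeta$ uniformly in $r$. Moreover,
$$0\le\eta_{r/2}\le e_r\le\eta_r\le e_{2r}\lesssim r.$$
We fix a small constant $r_0>0$, depending only on $a_0$, and assume that $r\le r_0$.

\begin{lemma}\label{l31}
Let $\zeta\in\Sigma$. Then $\eta_r(\zeta)>0$, $r\le\tau(2\eta_r(\zeta))$, and
$$0\le\rho\big(\zeta+(s,m(\zeta)s)\big)\lesssim\eta_r(\zeta)\qquad\text{for }|s|\le r.$$
\end{lemma}

\begin{proof}
Let $\mu$ attain the minimum in $e_r(\zeta)$. Applying \eqref{supp} to the points $\zeta+(s,\mu s)$ gives $r|\mu-m(\zeta)|\le e_r(\zeta)$. Together with \eqref{supp}, this proves the displayed inequalities. If $e_r(\zeta)=0$, then $b\Om$ contains a disc, contrary to strict convexity. Finally, the points $\zeta+(s,\mu s+2e_r(\zeta))$, $|s|\le r$, lie in $\Om$.
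\end{proof}

For $p\in\Sigma$ put
$$\ell_p(\zeta)=\Phi(\zeta,p),\qquad \pi_p(\zeta_1)=\big(\zeta_1,\ p_2+m(p)(\zeta_1-p_1)\big).$$
Thus $\pi_p$ parametrizes the complex tangent line $\{\ell_p=0\}$. Let $t_p(\zeta_1)$ be the imaginary part of its second coordinate, so that $\Im\ell_p(\zeta)=t-t_p(\zeta_1)$. We will use the identity
\begin{equation}\label{id}
\Phi(z,\zeta)=\Phi(z,p)-\ell_p(\zeta)+\big(m(p)-m(\zeta)\big)v .
\end{equation}

\begin{lemma}\label{l32}
For $p\in\Sigma$ there is a function $D_p(\zeta_1,t)\ge0$ with
\begin{equation}\label{dini}
\int_\R\frac{D_p(\zeta_1,t)}{(t-t_p(\zeta_1))^2}\,dt\lesssim1\qquad\text{for every }\zeta_1,
\end{equation}
such that, for all $\zeta\in\Sigma$ with $|\zeta_1-p_1|\le r/2$,
\begin{align}
\eta_r(\zeta)&\le2\eta_r(\pi_p(\zeta_1))+4D_p,\label{eta}\\
r|m(\zeta)-m(p)|&\lesssim\eta_r(p)+\min\big\{D_p,\ |\alpha(\zeta)-\alpha(p)|\,|\ell_p(\zeta)|\big\}.\label{slope}
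\end{align}
\end{lemma}

\begin{proof}
Fix $\zeta_1$ and omit it from the notation. The function $q(x)=(h(t_p+x)-h(t_p))/x$ is bounded and nondecreasing. With $x=t-t_p$, define
$$D_p=\int_0^1x\big(q(x/\eps)-q(x)\big)\,d\eps .$$
The integrand is nonnegative, and $\int_\R(q(x/\eps)-q(x))\,dx/x\le2\no q_\infty\ln(1/\eps)$. This proves \eqref{dini}.

Let $\zeta^0$ and $\zeta^1$ be the points of $\{\rho=0\}$ over $(\zeta_1,t_p)$ and $(\zeta_1,t_p+x/\eps)$. Then
$$(1-\eps)\zeta^0+\eps\zeta^1=\zeta+\big(0,\ x(q(x/\eps)-q(x))\big).$$
Taking the same convex combination of $\zeta^1$ with an optimal disc at $\zeta^0$, we get
$$e_{(1-\eps)R'}(\zeta)\le e_{R'}(\zeta^0)+x\big(q(x/\eps)-q(x)\big).$$
For $r<R<2r$ choose $R'=(R+2r)/2$ and $\eps=(2r-R)/(2r+R)$. Then $(1-\eps)R'=R$ and $|dR/d\eps|\le4r$. Averaging in $R$ gives \eqref{eta}, since $\eta_r(\zeta^0)=\eta_r(\pi_p(\zeta_1))$.

For $|s|\le r/2$, Lemma \ref{l31} gives $\rho(\pi_p(\zeta_1+s))\lesssim\eta_r(p)$. Also
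$$\Phi(\pi_p(\zeta_1+s),\zeta)=-\ell_p(\zeta)+(m(p)-m(\zeta))s.$$
By \eqref{supp}, with a suitable choice of $s$,
$$\frac r2|m(\zeta)-m(p)|\le C\eta_r(p)+E,\qquad E=-\Re\big[(1+i\alpha(\zeta))\ell_p(\zeta)\big].$$
Since $\Re[(1+i\alpha(p))\ell_p(\zeta)]\ge0$, we have $E\le|\alpha(\zeta)-\alpha(p)|\,|\ell_p(\zeta)|$. On the other hand, $\rho(\pi_p(\zeta_1))\ge0$ implies $\Re\ell_p(\zeta)\ge h(t)-h(t_p)$, and convexity gives $\alpha(\zeta)x\le h(t+x)-h(t)$. Hence
$$E\le h(t_p+2x)-2h(t_p+x)+h(t_p)=2x\big(q(2x)-q(x)\big)\le4D_p .$$
This proves \eqref{slope}.
\end{proof}

The next lemma compares $\Phi$, as a function of $\zeta$, with finitely many holomorphic affine functions. We write
$$P_r(z,\zeta)=\frac{\eta_r(\zeta)}{(|\Phi(z,\zeta)|+\eta_r(\zeta))^2}.$$

\begin{lemma}\label{l33}
Let $z\in\Om$, let $Q\subset\C$ be a closed disc of radius $r/4$, and put $K=1+\dist(z_1,Q)/r$ and $\Sigma_Q=\{\zeta\in\Sigma:\zeta_1\in Q\}$. There are $J\lesssim K$ points $p^j\in\Sigma_Q$ and positive functions $\beta_j(\zeta_1)$ on $Q$, with bounded Lipschitz constants, with the following property. Put $\ell_j=\ell_{p^j}$, $D_j=D_{p^j}$ and $n_j=(|\ell_j|^2+\beta_j^2)^{1/2}$. Then on $\Sigma_Q$,
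\begin{gather}
\min_jn_j\lesssim K(|\Phi|+\eta_r),\label{low}\\
\eta_r\lesssim\beta_j+D_j,\qquad|\Phi+\eta_r+\ell_j|\lesssim K(\beta_j+D_j)\qquad\text{for every }j.\label{up}
\end{gather}
For each $\zeta_1\in Q$, the following integrals over the slice of $\Sigma$ satisfy
\begin{equation}\label{P}
\int\frac{\beta_j+D_j}{n_j^2}\,dt\lesssim1,\qquad\int P_r\,dt\lesssim K^3 .
\end{equation}
\end{lemma}

\begin{proof}
Cover $\Sigma_Q$ by $J\lesssim K$ nonempty compact sets $E_j\subset\Sigma_Q$, on each of which $\alpha$ varies by at most $c/K$. Here $c$ is a small constant. Let $p^j$ minimize $|\Phi(z,\cdot)|+\eta_r$ on $E_j$, let $\delta_j>0$ be the minimum, and put
$$\beta_j(\zeta_1)=\delta_j+\eta_r(\pi_{p^j}(\zeta_1)).$$
Since $|v|\lesssim Kr$ on $\Sigma_Q$, the inequalities \eqref{up} follow from \eqref{id}, \eqref{eta} and the first bound in \eqref{slope}.

If $\zeta\in E_j$, then \eqref{id} and the second bound in \eqref{slope} give
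$$|\ell_j|\le|\Phi|+CK\delta_j+Cc|\ell_j| .$$
We choose $c$ with $Cc\le\frac12$. As $\delta_j\le|\Phi|+\eta_r$ on $E_j$, we obtain $|\ell_j|\lesssim K(|\Phi|+\eta_r)$. Since $\eta_r$ is Lipschitz, $\beta_j\le\delta_j+\eta_r(\zeta)+C|\ell_j|$. This proves \eqref{low}.

The first estimate in \eqref{P} follows from \eqref{dini} and $n_j^2\ge\beta_j^2+(\Im\ell_j)^2$. The second follows from the first, because \eqref{low} and \eqref{up} give $P_r\lesssim K^2\sum_j(\beta_j+D_j)/n_j^2$.
\end{proof}

\section{Estimates on convex domains in \texorpdfstring{$\C^2$}{C2}}\label{s4}

In this section we prove Theorem \ref{t1}.(i). The integral of $|\Phi+\eta_r|^{-1}$ in $t$ is in general logarithmically large. The first lemma shows that this loss disappears when the kernel is tested against a closed form.

\begin{lemma}\label{l41}
Let $B=B(p,b)$, where $p\in\Sigma$, $b\le r/4$ and $B\cap b\Om\subset\Sigma$. Let $g\in C_c^\infty(B)$ satisfy $|g|+b|\nabla g|\le1$. Then, for $z\in\Om$ and $K=1+|z_1-p_1|/r$,
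$$\Big|\int_\Sigma\frac{g\,\phi\wedge\om}{v\,(\Phi+\eta_r)}\Big|\lesssim K^3\frac{b^2}{b+|z_1-p_1|}.$$
\end{lemma}

\begin{proof}
Apply Lemma \ref{l33} to the disc $Q$ centered at $p_1$. On $Q\times\C$ define the Lipschitz functions
$$\Psi_j=-\frac{\bar\ell_j}{n_j^2},\qquad\theta_j=\frac{n_j^{-2}}{\sum_kn_k^{-2}},\qquad\Psi=\sum_j\theta_j\Psi_j .$$
Let $n=\min_jn_j$, so that $\theta_j\le n^2/n_j^2\le n/n_j$. By \eqref{sector}, \eqref{low} and \eqref{up}, on $\Sigma_Q$ we have
$$\Big|\frac1{\Phi+\eta_r}-\Psi_j\Big|=\frac{|\beta_j^2+\bar\ell_j(\Phi+\eta_r+\ell_j)|}{|\Phi+\eta_r|\,n_j^2}\lesssim K^2\frac{\beta_j+D_j}{n\,n_j}.$$
Hence \eqref{P} gives $\int|(\Phi+\eta_r)^{-1}-\Psi|\,dt\lesssim K^3$. Since
\begin{equation}\label{area}
\int_{|\zeta_1-p_1|<b}\frac{dA(\zeta_1)}{|v|}\lesssim\frac{b^2}{b+|z_1-p_1|},
\end{equation}
we may replace $(\Phi+\eta_r)^{-1}$ by $\Psi$.

We claim that, for almost every $\zeta_1\in Q$,
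\begin{equation}\label{dPsi}
\int_\C|\dib\Psi|\,dA(\zeta_2)\lesssim J^2,
\end{equation}
where $\dib$ acts in both variables. First, since $\ell_j$ is holomorphic,
$$|\dib\Psi_j|=n_j^{-4}\,|\beta_j^2\,d\bar\ell_j-2\beta_j\bar\ell_j\,\dib\beta_j|\lesssim\beta_j/n_j^3,$$
and this has a bounded integral in $\zeta_2$. Next put $\gamma_j=\dib\ln n_j^2$, so that $|\gamma_j|\lesssim1/n_j$. Then
$$\sum_j\Psi_j\,\dib\theta_j=-\sum_{j<k}\theta_j\theta_k(\Psi_j-\Psi_k)(\gamma_j-\gamma_k).$$
Let $s$ be the distance between $(\ell_j,\beta_j)$ and $(\ell_k,\beta_k)$ in $\C\times\R$. It depends only on $\zeta_1$. The identity $\big|x/|x|^2-y/|y|^2\big|=|x-y|/(|x||y|)$ gives $|\Psi_j-\Psi_k|\le s/(n_jn_k)$. Also $\theta_j\theta_k\le\min(n_j,n_k)^2/\max(n_j,n_k)^2$. So the term with indices $j,k$ is
$$\lesssim\frac s{\max(n_j,n_k)^3}\lesssim\frac s{(|\ell_j|+s)^3},$$
which again has a bounded integral in $\zeta_2$. This proves \eqref{dPsi}.

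We also have $\int_{|\zeta_2-p_2|<b}|\Psi|\,dA(\zeta_2)\lesssim Jb$, and therefore $\int|\dib(g\Psi)|\,dA(\zeta_2)\lesssim K^2$. Put $v_\eps=\bar v/(|v|^2+\eps^2)$. Since $\dib\phi=0$, Stokes' theorem gives
$$\int_{b\Om}v_\eps\,g\Psi\,\phi\wedge\om=\int_\Om\big(v_\eps\,\dib(g\Psi)+g\Psi\,\dib v_\eps\big)\wedge\phi\wedge\om .$$
The first term on the right is at most $CK^2$ times the integral in \eqref{area}. As $\eps\to0$, the measures $|\dib v_\eps|\,dA(\zeta_1)$ have bounded mass and concentrate at $z_1$. So in the limit the second term vanishes if $|z_1-p_1|>b$, and it is $O(Jb)$ otherwise. The lemma follows.
\end{proof}

In the rest of this section $K=1+|v|/r$. The second lemma provides the weights.

\begin{lemma}\label{l42}
Let $p\in\Sigma\cap\supp\chi$ and $b=\eta_r(p)$. There are a number $S\gtrsim b$ and a holomorphic function $G(z,\zeta)$ on $\Om\times B(p,b)$ such that
$$|G|+b|\nabla_{z,\zeta}G|\lesssim K^{-10},\qquad G=\Big(1+\frac{z_2-\zeta_2}S\Big)^{-20}\quad\text{when }z_1=\zeta_1 .$$
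\end{lemma}

\begin{proof}
The maximum of $\rho(p+(s,m(p)s))$ over $|s|\le2r$ is at least $e_{2r}(p)\ge b$. So this function equals $b$ at some $s$ with $0<|s|\le2r$. The point $p'=p+(s,m(p)s+b)$ belongs to $\Sigma$ if $r_0$ is small, and
$$\Phi(p,p')=(m(p')-m(p))s-b.$$
By \eqref{supp}, $S_0:=|(m(p')-m(p))s|\gtrsim b$. Hence $\Phi(\zeta,p)$ and $\Phi(\zeta,p')$ are $O(S_0)$ for $\zeta\in B(p,b)$. Let $S$ be a large constant multiple of $S_0$, and put
\begin{align*}
A&=z_2-\zeta_2-m(p)v+S=\Phi(z,p)+S-\Phi(\zeta,p),\\
A'&=z_2-\zeta_2-m(p')v+S=\Phi(z,p')+S-\Phi(\zeta,p').
\end{align*}
By \eqref{sector}, $|A|\gtrsim S$ and $|A'|\gtrsim S$. Moreover $|A-A'|=S_0|v|/|s|\gtrsim S|v|/r$. Thus $|AA'|\gtrsim KS^2$, and $G=(S^2/(AA'))^{10}$ has the stated properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}.(i)]
{\it Step 1: the modified kernel.} For $a>0$ define
$$\Gamma_a=21\int_a^\infty\frac{s^{20}\,ds}{(s+\Phi)^{22}}=\frac1\Phi\Big(1-\Big(\frac a{a+\Phi}\Big)^{21}\Big).$$
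Using \eqref{sector}, and treating $|\Phi|\le a$ and $|\Phi|\ge a$ separately, we see that
\begin{equation}\label{Ga}
|\Gamma_a|\lesssim\frac1{a+|\Phi|},\qquad|\nabla_z\Gamma_a|\lesssim\frac1{(a+|\Phi|)^2},\qquad
\Big|\Gamma_a-\frac1{\Phi+a}\Big|\lesssim\frac a{(a+|\Phi|)^2}.
\end{equation}
Let $r$ run through $r_0,r_0/2,r_0/4,\dots$. For a given $r$ write
$$a=\eta_{r/2}(\zeta),\qquad b=\eta_r(\zeta),\qquad\lambda_r=\Gamma_a-\Gamma_b.$$
The integral formula for $\Gamma_a$ gives
\begin{equation}\label{la}
|\lambda_r|+(a+|\Phi|)|\nabla_z\lambda_r|\lesssim\frac{(1+|\Phi|/b)^{-21}}{a+|\Phi|}.
\end{equation}

The function $\eta_r$ is positive and Lipschitz on $\Sigma$. So the Whitney covering argument gives, for a small constant $c$, finitely many balls $B_i=B(p^i,c\,\eta_r(p^i))$ of bounded overlap, with $p^i\in\Sigma\cap\supp\chi$, and functions $\chi_i\in C_c^\infty(B_i)$ such that
$$\sum_i\chi_i=\chi\ \text{ on }\Sigma,\qquad|\chi_i|+\eta_r(p^i)|\nabla\chi_i|\lesssim1 .$$
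We take $c$ so small that $b\approx\eta_r(p^i)$ on $B_i$ and the radius of $B_i$ is at most $r/8$. Let $S_i$ and $G_i$ be given by Lemma \ref{l42} at $p^i$, and put $W_i=(1+\Phi/S_i)^{20}G_i$. Then $W_i$ is holomorphic in $z$ and equals $1$ when $v=0$. On $B_i\cap\Sigma$,
\begin{equation}\label{W}
\begin{gathered}
|W_i|+b|\nabla_zW_i|\lesssim K^{-10}(1+|\Phi|/b)^{20},\\
|W_i-G_i|\lesssim K^{-10}|\Phi|/b\quad\text{if }|\Phi|\le b .
\end{gathered}
\end{equation}
Define
$$k_r=\lambda_r\sum_i\chi_iW_i\quad(r\le r_0),\qquad k_{2r_0}=\chi\,\Gamma_{\eta_{r_0}(\zeta)},\qquad
I_r(z)=\int_\Sigma\frac{k_r(z,\zeta)}v\,\phi\wedge\om .$$
By \eqref{la} and \eqref{W},
\begin{equation}\label{k}
|k_r|\lesssim\frac{K^{-10}\,b}{(a+|\Phi|)(b+|\Phi|)},\qquad|\nabla_zk_r|\lesssim\frac{K^{-10}}{(a+|\Phi|)^2}.
\end{equation}
By \eqref{Ga}, these bounds also hold for $r=2r_0$ if we then put $a=\eta_{r_0}(\zeta)$ and $b=1$.

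For $z$ in a compact subset of $\Om$, $|\Phi|$ is bounded below. Since $b\lesssim r$, the series $k=\sum_{r\le2r_0}k_r$ converges uniformly there. When $v=0$ it telescopes to $\chi/\Phi$. Consequently $(k-\chi/\Phi)/v$ is holomorphic in $z\in\Om$, and by the maximum principle it is locally bounded, uniformly in $\zeta$. Thus $\sum_rI_r-\mathcal M\phi$ is holomorphic and linear in $\phi$. By Section \ref{s2}, it remains to estimate $\sum_rI_r$.

\smallskip
{\it Step 2: the supnorm estimate.} We show that
\begin{equation}\label{Ir}
|I_r(z)|\lesssim r\qquad(z\in\Om).
\end{equation}
For $r=2r_0$, \eqref{Ga} and \eqref{P} allow us to replace $\Gamma_{\eta_{r_0}}$ by $(\Phi+\eta_{r_0})^{-1}$. We then split $\chi$ into boundedly many pieces and apply Lemma \ref{l41}.

Let $r\le r_0$ and fix $z$. On each $B_i$, both $K$ and $b$ are constant up to bounded factors. We claim that
\begin{equation}\label{ball}
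\Big|\int_\Sigma\frac{\chi_i\lambda_rW_i}v\,\phi\wedge\om\Big|\lesssim\int_{B_i\cap\Sigma}K^{-5}(P_{r/2}+P_r)\frac{d\sigma}{|v|}.
\end{equation}
There are two cases.

{\it Case 1: $|\Phi|>b$ everywhere on $B_i\cap\Sigma$.} Then $|\lambda_rW_i|\lesssim K^{-10}P_r$ by \eqref{la} and \eqref{W}, and \eqref{ball} follows.

{\it Case 2: $|\Phi(z,p)|\le\eta_r(p)$ at some $p\in B_i\cap\Sigma$.} Then \eqref{id} and \eqref{slope} give $|\Phi|\lesssim Kb$ on $B_i\cap\Sigma$. Hence $1/b\lesssim K^2P_r$ there. Next,
$$\Big|\lambda_rW_i-\frac{G_i}{\Phi+a}\Big|\lesssim K^{-10}\Big(\frac1b+P_{r/2}\Big)\lesssim K^{-8}(P_r+P_{r/2}).$$
Indeed, where $|\Phi|\ge b$ both terms on the left are $O(K^{-10}/b)$. Where $|\Phi|\le b$, we write the difference as
$$\lambda_r(W_i-G_i)+G_i\Big(\Gamma_a-\frac1{\Phi+a}\Big)-G_i\Gamma_b$$
and use \eqref{Ga}, \eqref{la} and \eqref{W}. Finally we apply Lemma \ref{l41}, with $r/2$ in place of $r$, to a multiple of $\chi_iG_i(z,\cdot)$. Since $\sigma(B_i\cap\Sigma)\approx b^3$, we obtain
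$$\Big|\int_\Sigma\frac{\chi_iG_i\,\phi\wedge\om}{v\,(\Phi+a)}\Big|\lesssim\frac{K^{-7}b^2}{b+|z_1-p_1^i|}\lesssim\int_{B_i\cap\Sigma}K^{-5}P_r\frac{d\sigma}{|v|}.$$
This proves \eqref{ball}.

Summing \eqref{ball} over $i$ and using \eqref{P} at the scales $r$ and $r/2$, we get
$$|I_r(z)|\lesssim\int_\C\Big(1+\frac{|v|}r\Big)^{-2}\frac{dA(\zeta_1)}{|v|}\lesssim r .$$
So \eqref{Ir} holds, and $\sum_r|I_r|\lesssim1$.

\smallskip
{\it Step 3: the $f$-H\"older estimate.} Let $z,z'\in\Om$, $d=|z-z'|$ and $v'=z_1'-\zeta_1$. Put $a_*=\min_\Sigma\eta_{r/2}\lesssim r$. We claim that
\begin{equation}\label{diff}
|I_r(z)-I_r(z')|\lesssim r\min\big\{1,(\tau(d)/r)^{3/2}\big\}.
\end{equation}
By Lemma \ref{l31}, $r\le2\tau(2a_*)$. If $a_*\le d$, then $r\lesssim\tau(d)$, and \eqref{diff} follows from \eqref{Ir}.

Suppose that $a_*>d$. Then Lemma \ref{ltau} gives $d/a_*\lesssim(\tau(d)/r)^2$. From \eqref{k}, \eqref{P} and the Cauchy--Schwarz inequality we have
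$$\int|\nabla_zk_r|\,dt\lesssim\frac{K^{-7}}{a_*},\qquad\int|k_r|\,dt\lesssim K^{-7}\Big(\frac r{a_*}\Big)^{1/2}.$$
For the second bound we used
$$\frac b{(a+|\Phi|)(b+|\Phi|)}=\Big(\frac ba\Big)^{1/2}\Big(\frac a{(a+|\Phi|)^2}\Big)^{1/2}\Big(\frac b{(b+|\Phi|)^2}\Big)^{1/2}.$$
Now write
$$\frac{k_r(z,\zeta)}v-\frac{k_r(z',\zeta)}{v'}=\frac{k_r(z,\zeta)-k_r(z',\zeta)}{v'}+k_r(z,\zeta)\Big(\frac1v-\frac1{v'}\Big).$$
For $0<\kappa<2$ we have $\int_\C K^{-7}|\zeta_1-w|^{-\kappa}dA(\zeta_1)\lesssim r^{2-\kappa}$, uniformly in $z_1$ and $w$. Integrating the gradient along the segment $[z,z']$, we see that the first term contributes $O(rd/a_*)$. Since $|1/v-1/v'|\lesssim d^{3/4}(|v|^{-7/4}+|v'|^{-7/4})$, the second contributes $O\big((r/a_*)^{1/2}d^{3/4}r^{1/4}\big)$. Both are $O(r(d/a_*)^{3/4})$. Together with \eqref{Ir}, this proves \eqref{diff}.

The sum of \eqref{diff} over dyadic $r$ is $O(\tau(d))$, and the proof is complete.
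\end{proof}

\section{Sharpness, and the domains \texorpdfstring{\eqref{Om1} and \eqref{Om2}}{of general type}}\label{s5}

In this section constants may depend on $\Om$ and $f$.

\begin{proof}[Proof of Theorem \ref{t1}.(ii)]
The operator $\dib$ maps the Banach space $\{u\in\Lambda^f(\Om):\dib u\in L^\infty\}$ onto the space of bounded closed forms. By the open mapping theorem, solutions can be chosen with $\no u_f\lesssim\no\phi_\infty$.

Let $\eps>0$ be a small constant and $0<d<1$. Let $\Delta=\{p+\lambda V:|\lambda|<R\}\subset\Om$ be a disc with $\delta_{b\Om}(p)\le\eps d$. Take a supporting hyperplane at a boundary point nearest to $p$. Let $\ell$ be the holomorphic affine function with $\ell(p)>0$ whose real part on $\Om$ is the distance to this hyperplane. Since $\Re\ell>0$ on $\Delta$, we have $|\ell|\le2\eps d$ on $\Delta$. On the disc $(1-d)\Delta\subset\Om$ we have $\Re\ell\ge a_0d$. Put
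$$g=\Big(1+\frac\ell{\sqrt\eps\,d}\Big)^{-1},\qquad\phi=g\,\dib\,\overline{\langle z,V\rangle}.$$
Then $\phi$ is closed and $|g|\le1$ on $\Om$. Moreover $|g-1|\le2\sqrt\eps$ on $\Delta$, and $|g|\le\sqrt\eps/a_0$ on $(1-d)\Delta$. Let $u$ be a solution with $\no u_f\lesssim1$; it is smooth in $\Om$. The function
$$U(\lambda)=u(p+\lambda V)-u\big((1-d)(p+\lambda V)\big)$$
satisfies $|U|\lesssim1/f(d^{-1})$, and $\Re(\di U/\di\bar\lambda)\ge\frac12$ if $\eps$ is small. By Stokes' theorem, for $R'<R$,
$$\pi R'^2\le\Big|\int_{|\lambda|=R'}U\,d\lambda\Big|\lesssim\frac{R'}{f(d^{-1})}.$$
Hence $\tau(\eps d)\lesssim1/f(d^{-1})$, and Lemma \ref{ltau} finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
We show that $\tau(d)\lesssim\sqrt{F^*(d)}$ for small $d$. Since $F^*$ is concave, $d\lesssim F^*(d)$ and $F^*(Cd)\lesssim F^*(d)$. Let $\Om$ contain a disc of center $p$, direction $V$ and radius $R$, with $\delta_{b\Om}(p)\le d$. Near the strongly convex part of $b\Om$ we have $R\lesssim d^{1/2}$. Otherwise, after multiplying $R$ by a small constant, we may assume that the disc lies in a fixed compact subset of $U$.

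On the disc $\rho<0$, while $\rho(p)\ge-Cd$. By convexity, $R\,|\sum_j\rho_j(p)V_j|\lesssim d$. As $|\rho_2|\gtrsim1$, either $R\lesssim d$ or $|V_1|\gtrsim1$. In the latter case choose $|\lambda|=R/2$ so that $s=\lambda V_1$ is real. Let $x=|p_1|$ in the case \eqref{Om1} and $x=|\Re p_1|$ in the case \eqref{Om2}. The convexity of $\varrho$ and $F$ gives
$$2Cd\ge\rho(p+\lambda V)+\rho(p-\lambda V)-2\rho(p)\ge2F(x^2+s^2)-2F(x^2)\ge2F(s^2).$$
Therefore $R^2\lesssim F^*(d)$, and Theorem \ref{t1}.(i) applies.

If $\varrho$ depends only on $z_2$, choose $p_2$ with $\varrho(p_2)=-d$ and $|p_2|\lesssim d$. Then $\Om$ contains the disc $\{|z_1|<\sqrt{F^*(d)},\ z_2=p_2\}$. So $\tau(d)\approx\sqrt{F^*(d)}$, and Theorem \ref{t1}.(ii) shows that $f$ is best possible.
\end{proof}

\section{Failure of supnorm estimates in \texorpdfstring{$\C^n$, $n\ge3$}{higher dimensions}}\label{s6}

The notation of this section is independent of the previous ones. Write $y_j=\Im z_j$. Let $\kappa$ be a smooth, convex, nondecreasing function on $\R$ which vanishes exactly on $(-\infty,0]$. Define
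\begin{equation}\label{Om3}
\Om=\Big\{z\in\C^n:\ y_1>0,\ \ \frac{y_2^2}{y_1}-y_3+\kappa\Big(|z_1-i|^2-\frac1{16}\Big)+\kappa\Big(\sum_{j=2}^n|z_j|^2-100\Big)<0\Big\}.
\end{equation}
After multiplying $\kappa$ by a large constant, $\Om$ is bounded and $|z_1-i|<\frac12$ on $\bar\Om$. The defining function is smooth and convex for $y_1>0$, and it takes negative values. So $\Om$ is a convex domain with $C^\infty$ boundary.

We will construct closed forms $\phi$, smooth on $\bar\Om$ and with coefficients bounded by $1$, all of whose solutions have arbitrarily large supnorm. The domain for $n=3$ is both a slice and the projection of the domain for $n>3$, and solutions are smooth in $\Om$. Hence it suffices to do this for $n=3$.

On $\{y_1>0\}$ we use the coordinates $w\in\C$, $x\in\R^3$, $s\in\R$ given by
$$z=\gamma(w,x,s)=\big(w,\ x_1w+x_2,\ x_1^2w+x_3+is\big).$$
Thus $x_1=y_2/y_1$ and $s=y_3-y_2^2/y_1$. We have $s\ge0$ on $\bar\Om$. With $Q=(0,1)^3$,
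$$\gamma(w,x,s)\in\Om\qquad\text{for }|w-i|\le\tfrac14,\ x\in\bar Q,\ 0<s\le1 .$$
The map $\gamma$ is holomorphic in $w$. Consider the vector fields
$$X=\frac\di{\di x_1},\qquad Y=\frac\di{\di x_2}+2x_1\frac\di{\di x_3},\qquad L=X-iY .$$

\begin{lemma}\label{l61}
Let $u$ be holomorphic in $\Om\cap\{|z_1-i|<\eps\}$, and let $0<s\le1$. Then the function $u_1(x)=\di_w(u\circ\gamma)(i,x,s)$ satisfies $L^3u_1=0$ on $Q$.
\end{lemma}

\begin{proof}
The chain rule gives $(X-wY)(u\circ\gamma)=0$. With $u_0(x)=u(\gamma(i,x,s))$, it follows that $Lu_0=0$ and $Lu_1=Yu_0$. Since $[L,Y]=2\di_{x_3}$ commutes with $L$, we get $L^2u_1=2\di_{x_3}u_0$ and $L^3u_1=0$.
\end{proof}

Choose a real function $\psi\in C_c^\infty(0,1)$, not identically zero, such that $|\psi|\le1$ and
\begin{equation}\label{mom}
\int\psi(t)\,t^le^{\pm t^2}dt=0\qquad(l=0,1,2).
\end{equation}
For integers $k\ge1$ put
$$\nu_k(x)=\sum_{j\in\mathbb Z}\psi(kx_1-j)\cos(k^2x_3-2kjx_2).$$
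The terms have disjoint supports, so $|\nu_k|\le1$.

\begin{lemma}\label{l62}
Let $R\in C_c^\infty(Q)$. If $u_1$ is smooth on $Q$ and $L^3u_1=0$, then
$$\Big|\int u_1R\,\nu_k\,dx\Big|\le\frac{C_R}k\sup_Q|u_1| .$$
\end{lemma}

\begin{proof}
Since $\frac d{dt}\pm2t=e^{\mp t^2}\frac d{dt}e^{\pm t^2}$, the conditions \eqref{mom} give $\psi=(\frac d{dt}\pm2t)^3\psi_\pm$ for some $\psi_\pm\in C_c^\infty(0,1)$. On a function $\psi_0(kx_1-j)e^{\pm i(k^2x_3-2kjx_2)}$, the field $L$ acts by replacing $\psi_0$ with $k(\frac d{dt}\pm2t)\psi_0$. Hence $\nu_k=k^{-3}L^3\sigma_k$ for a smooth function $\sigma_k$ with $L^l\sigma_k=O(k^l)$, $0\le l\le3$. By the Leibniz rule, $R\nu_k=k^{-3}L^3(R\sigma_k)+O(1/k)$. The transpose of $L$ is $-L$, so $\int u_1L^3(R\sigma_k)\,dx=0$.
\end{proof}

We pair the $\nu_k$ with the theta functions
$$\Theta_k(z)=\sum_{j\in\mathbb Z}e^{i(k^2z_3-2kjz_2+j^2z_1)}
=e^{-k^2s}\sum_{j\in\mathbb Z}e^{iw(kx_1-j)^2}e^{i(k^2x_3-2kjx_2)} .$$
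They are holomorphic for $y_1>0$, and $|\Theta_k|\le M$ on $\bar\Om$ for an absolute constant $M$. The entire function
$$\widehat\psi(w)=\int\psi(t)e^{iwt^2}dt$$
is not identically zero, because polynomials in $t^2$ are dense in $C[0,1]$. Fix $r_1\in(0,\frac14)$ such that $\widehat\psi\ne0$ for $0<|w-i|\le r_1$. For $0<\eps<r_1/4$ put
$$A=\{\eps\le|w-i|\le r_1\},\qquad\bar\Om_A=\{z\in\bar\Om:z_1\in A\}.$$
Let $\mathcal A$ be the space of smooth functions on $\{y_1>0\}$ which are holomorphic in $(z_2,z_3)$.

\begin{lemma}\label{l63}
(i) Let $F(w,x)$ be continuous on $A\times\bar Q$. As $k\to\infty$ we have, at $s=0$ and uniformly in $w\in A$,
$$\int_QF\nu_k\,dx\to0,\qquad\int_QF\Theta_k\,dx\to0,\qquad\int_QF\Theta_k\nu_k\,dx\to\tfrac12\widehat\psi(w)\int_QF\,dx .$$

(ii) Let $F$ be continuous on $\bar\Om_A$. The distance from $F\Theta_k$ to $\mathcal A$, in the supnorm on $\bar\Om_A$, tends to $0$.
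\end{lemma}

\begin{proof}
(i) By approximation we may assume that $F$ is smooth. Integration by parts in $x_3$ disposes of all terms with a factor $e^{\pm ik^2x_3}$ or $e^{2ik^2x_3}$. This proves the first two limits. The remaining part of $\Theta_k\nu_k$ is
$$\frac12\sum_{j,j'}\psi(kx_1-j')\,e^{iw(kx_1-j)^2}e^{-2ik(j-j')x_2}.$$
This is a fixed periodic function of $(kx_1,kx_2)$, with periods $1$ and $\pi$. It depends continuously on $w$ and has mean $\frac12\widehat\psi(w)$. The third limit follows.

(ii) By the Stone--Weierstrass theorem we may assume that $F$ is a polynomial in $w,\bar w,x,s$. In the $j$th term of $F\Theta_k$, replace the arguments $(x_1,x_2,x_3,s)$ of $F$ by
$$\Big(\frac jk,\ z_2-\frac jkz_1,\ z_3-\frac{j^2}{k^2}z_1,\ 0\Big).$$
The resulting series belongs to $\mathcal A$. Put $t=kx_1-j$. On $\bar\Om_A$, the replacement changes $F$ by at most $C(k^{-1}+s)(1+|t|)^C$. The $j$th term of $\Theta_k$ has modulus at most $e^{-k^2s-t^2/2}$. So the total error is $O(1/k)$.
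\end{proof}

\begin{lemma}\label{l64}
There are $\mu\in C_c^\infty(Q)$, real-valued with $\int|\mu|\,dx\le2$, and $g\in\mathcal A$, with $|g|\le1$ on $\bar\Om_A$, such that
\begin{gather}
\Big|\int u_1\mu\,dx\Big|\le\eps\sup_Q|u_1|\qquad\text{whenever $u_1$ is smooth and }L^3u_1=0,\label{kill}\\
\Re\int g(\gamma(w,x,0))\,\mu(x)\,dx>\frac14\qquad\text{for all }w\in A.\label{see}
\end{gather}
\end{lemma}

\begin{proof}
Choose $0<\alpha<\frac13$ so small that $\beta:=2\alpha M/\min_A|\widehat\psi|$ satisfies $\beta\le\frac14$ and $\beta^2\le\alpha$. Choose $N$ with $(1-3\alpha)^N\le\frac18$, and let $\epsilon'>0$ be small in terms of $N$ and $\eps$. We construct probability densities $R_l\in C_c^\infty(Q)$ and functions $g_l\in\mathcal A$ with $\max_{\bar\Om_A}|g_l|<1$, for $0\le l\le N$. We start with any $R_0$ and with $g_0=0$.

Given $R_l$ and $g_l$, put $F_l=1-|g_l|^2$. For large $k$ define
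$$R_{l+1}=c_kR_l(1+\nu_k),\qquad\tilde g=g_l+\frac{2\alpha F_l}{\widehat\psi(z_1)}\Theta_k .$$
Here $c_k$ normalizes the integral, and $c_k\to1$ by Lemma \ref{l63}.(i). On $\bar\Om_A$ we have $|\tilde g|\le|g_l|+\frac14F_l\le\frac12(1+|g_l|)$. By Lemma \ref{l63}.(ii), we can choose $g_{l+1}\in\mathcal A$ with $g_{l+1}-\tilde g=o(1)$ uniformly on $\bar\Om_A$ as $k\to\infty$. In particular $\max_{\bar\Om_A}|g_{l+1}|<1$ for large $k$.

For $w\in A$, with all integrals taken at $s=0$, put
$$m_l=\Re\int g_lR_l\,dx,\qquad e_l=\int|g_l|^2R_l\,dx .$$
Then $\int F_lR_l\,dx=1-e_l$. By Lemma \ref{l63}.(i), uniformly on $A$,
\begin{align*}
m_{l+1}&=m_l+\alpha(1-e_l)+o(1),\\
e_{l+1}&\le e_l+2\alpha\int(\Re g_l)F_lR_l\,dx+\beta^2\int F_l^2R_l\,dx+o(1)\le e_l+3\alpha(1-e_l)+o(1),\\
\int g_{l+1}R_0\,dx&=\int g_lR_0\,dx+o(1).
\end{align*}
By Lemma \ref{l62}, $|\int u_1(R_{l+1}-R_l)\,dx|\le o(1)\sup_Q|u_1|$, uniformly over all solutions of $L^3u_1=0$. We fix $k$ so large that all these $o(1)$ terms are at most $\epsilon'$ in modulus. This completes the inductive step.

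The first two relations give $e_l\le3m_l+4l\epsilon'$. Hence
$$1-3m_{l+1}\le(1-3\alpha)(1-3m_l)+O(N\epsilon'),$$
and so $m_N\ge\frac7{24}-O(N^2\epsilon')$. Also $|\int g_NR_0\,dx|\le N\epsilon'$. If $\epsilon'$ is small enough, $g=g_N$ and $\mu=R_N-R_0$ satisfy \eqref{kill} and \eqref{see}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Let $g$ and $\mu$ be as in Lemma \ref{l64}. By continuity, \eqref{see} remains true with $\gamma(w,x,s)$ in place of $\gamma(w,x,0)$ for some $s\in(0,1]$, which we fix. Choose $\chi\in C_c^\infty(\eps,r_1)$ with $0\le\chi\le1$ and $\chi=1$ on $[2\eps,r_1/2]$. Define
$$\phi_\eps=\chi(|z_1-i|)\,\frac{(z_1-i)^2}{|z_1-i|^2}\,g(z)\,d\bar z_1 .$$
This form is smooth on $\bar\Om$, and its coefficient is bounded by $1$. It is closed because $g$ is holomorphic in $(z_2,z_3)$.

Let $u$ be a bounded solution of $\dib u=\phi_\eps$. It is smooth in $\Om$ and holomorphic for $|z_1-i|<\eps$. For $|w-i|\le\frac14$ put
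$$V(w)=\int u(\gamma(w,x,s))\,\mu(x)\,dx .$$
Then $|V|\le2\no u_\infty$. The function $u_1$ of Lemma \ref{l61} satisfies $|u_1|\le\no u_\infty/\eps$ by Cauchy's estimate. So \eqref{kill} gives $|V'(i)|\le\no u_\infty$. Differentiating the Cauchy--Pompeiu formula at $w=i$, we obtain
$$\frac1\pi\int\frac{\di V/\di\bar w}{(w-i)^2}\,dA(w)=\frac1{2\pi i}\int_{|w-i|=1/4}\frac{V(w)\,dw}{(w-i)^2}-V'(i).$$
The right side is at most $9\no u_\infty$ in modulus. Since $\gamma$ is holomorphic in $w$, the left side equals
$$\frac1\pi\int_A\frac{\chi(|w-i|)}{|w-i|^2}\Big(\int g(\gamma(w,x,s))\,\mu(x)\,dx\Big)dA(w),$$
and by \eqref{see} its real part is at least $\frac12\ln\frac{r_1}{4\eps}$. Therefore every solution satisfies
$$\no u_\infty\ge\frac1{18}\ln\frac{r_1}{4\eps},$$
and the right side tends to infinity as $\eps\to0$.

Suppose that every closed form which is continuous on $\bar\Om$ had a bounded solution. Then $\dib$ would map the Banach space $\{u\in L^\infty(\Om):\dib u\in C_{(0,1)}(\bar\Om)\}$ onto the Banach space of such forms. By the open mapping theorem, the forms $\phi_\eps$ would have uniformly bounded solutions. This contradiction proves the theorem.
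\end{proof}

\end{document}
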